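\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathscr H}
\newcommand{\G}{\mathscr G}
\newcommand{\cL}{\mathscr L}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fX}{\mathfrak X}
\newcommand{\OL}{{\rm OL}}
\newcommand{\Ob}{\Omega^\flat}
\newcommand{\e}{\varepsilon}
\newcommand{\ri}{{\rm i}}
\newcommand{\const}{\operatorname{const}}
\newcommand{\df}{\stackrel{\mathrm{def}}{=}}
\newcommand{\Pf}{{\bf Proof. }}
\newcommand{\bl}{\blacksquare}

\newtheorem{thm}{\hspace{\parindent}Theorem}[section]
\newtheorem{cor}[thm]{\hspace{\parindent}Corollary}
\newtheorem{lem}[thm]{\hspace{\parindent}Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Extension of operator Lipschitz and operator H\"older functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
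We prove that every operator Lipschitz function on a closed subset of the real line extends to an operator Lipschitz function on the whole line. The same holds for functions of normal operators and of commuting $n$-tuples of self-adjoint operators. The seminorm grows by a factor of at most $27$, for every set and every $n$. Then we identify the operator modulus of continuity with a $K$-functional and construct extensions that preserve this modulus up to an absolute constant. We also treat functions on arbitrary sets of noncommuting tuples, such as functions of dissipative operators. In that setting H\"older functions always have H\"older extensions of the same order, while Lipschitz functions need not have Lipschitz extensions.
\end{abstract}

\maketitle

\tableofcontents

\section{\bf Introduction}
\label{intr}

By the classical theorem of McShane \cite{McS} and Whitney \cite{W}, a Lipschitz function on a subset of $\R^n$ has a Lipschitz extension to $\R^n$. This paper is about the counterpart of that theorem in perturbation theory. A continuous function $f$ on a closed set $E\subset\R$ is called {\it operator Lipschitz} if
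$$
\|f(A)-f(B)\|\le C\|A-B\|
$$
for all self-adjoint operators $A$ and $B$ with spectra in $E$. This property is much more delicate than the Lipschitz condition. Farforovskaya \cite{F} found the first Lipschitz function that does not have it, and the results of McIntosh \cite{Mc} and Kato \cite{Ka} show that $|x|$ is such a function. It follows from the work of Johnson and Williams \cite{JW} that operator Lipschitz functions on $\R$ are differentiable everywhere. Necessary conditions and sufficient conditions in terms of Besov spaces go back to Peller \cite{Pe}; see the survey \cite{AP5}.

H\"older conditions behave better. Aleksandrov and Peller proved in \cite{AP1} that a function on $\R$ with modulus of continuity $\omega$ satisfies
\begin{equation}
\label{ost}
\|f(A)-f(B)\|\le\const\omega_*\big(\|A-B\|\big),\qquad
\omega_*(\delta)\df\delta\int_\delta^\infty\frac{\omega(t)}{t^2}\,dt.
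\end{equation}
In \cite{AP2}, which is our starting point, they obtained Lipschitz estimates, H\"older estimates and \eqref{ost} for analytic functions of maximal dissipative operators. Normal operators were treated in \cite{APPS} and commuting tuples in \cite{NP}.

The proofs of these estimates use the Fourier transform, and so they need a function that is defined everywhere. The same is true of arguments that differentiate along the segment from $A$ to $B$. However, $f(A)$ depends only on the values of $f$ on the spectrum, and the class $\OL(E)$ of operator Lipschitz functions on $E$ is defined intrinsically. These classes were studied in \cite{KS}, \cite{AP3}, \cite{AP4}, and \cite{AP5}. The basic question about them is whether $\OL(E)$ consists of the restrictions of functions in $\OL(\R)$.

The scalar constructions do not answer this question. McShane's formula is built from $|x|$ and from infima, and piecewise linear interpolation destroys differentiability. Extension of operator Lipschitz functions is the subject of the paper \cite{KST} by Kissin, Shulman, and Turowska. As far as we know, the question has remained open for general closed subsets of the line.

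We answer it in the affirmative in all dimensions. Let $E$ be a closed subset of $\R^n$ and suppose that
$$
\|f(A_1,\dots,A_n)-f(B_1,\dots,B_n)\|\le\max_j\|A_j-B_j\|
$$
for any two tuples of commuting self-adjoint operators with joint spectra in $E$. We prove in \S\,\ref{lip} that {\it $f$ has an extension $F$ to $\R^n$ such that
$$
\|F(A_1,\dots,A_n)-F(B_1,\dots,B_n)\|\le27\max_j\|A_j-B_j\|
$$
with no restriction on the spectra}. For finite $E$, the construction is a least squares procedure in a Fock space that depends on $f$.

In \S\,\ref{mod} we prove the full analog of McShane's theorem: {\it a function can be extended so that its entire operator modulus of continuity is preserved up to an absolute constant}. We also show that this modulus is equivalent to the $K$-functional between bounded functions and operator Lipschitz functions.

Section \ref{nc} deals with functions defined on an arbitrary set of tuples that need not commute. We prove that {\it a function with operator modulus of continuity $\omega$ extends to all tuples with modulus $\const\omega_*$}. In particular, H\"older functions have H\"older extensions of the same order.

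In \S\,\ref{dis} we apply this to the functional calculus of \cite{AP2}. We also show that commutativity is essential in the Lipschitz case: there is an operator Lipschitz function of normal operators that has no Lipschitz extension to dissipative matrices.

The definitions and the preliminary facts are collected in \S\,\ref{prel}. All operators in this paper are bounded, and $\const$ denotes absolute constants; in particular, they do not depend on $n$.

\section{\bf Operator moduli of continuity}
\label{prel}

{\bf 2.1. Functions of tuples.}
By a {\it tuple} we mean an $n$-tuple $X=(X_1,\dots,X_n)$ of self-adjoint operators, not necessarily commuting, on a nonzero separable Hilbert space $\h_X$. We put
$$
\|X\|\df\max_j\|X_j\|,\qquad\|[X,R]\|\df\max_j\|X_jR-RX_j\|.
$$
Let $\fS_n$ be the set of all tuples on the spaces $\C^N$ and $\ell^2$. We identify $\R^n$ with the set of tuples on $\C$.

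A {\it function} $f$ on a nonempty set $\fE\subset\fS_n$ assigns to each $X\in\fE$ an operator $f(X)$ on $\h_X$. If $X=X^1\oplus\dots\oplus X^m$ is a sum of elements of $\fE$, with repetitions allowed, then $f(X)$ stands for $f(X^1)\oplus\dots\oplus f(X^m)$. Taking the supremum over all such sums, we define
$$
\Ob_{f,\fE}(\delta)\df\sup\big\{\|[f(X),R]\|:~\|R\|\le1,~\|[X,R]\|\le\delta\big\},\quad\delta>0,
$$
and
$$
\|f\|_{\OL(\fE)}\df\sup_{\delta>0}\delta^{-1}\Ob_{f,\fE}(\delta),\qquad
\|f\|_\fE\df\sup_{X\in\fE}\|f(X)\|.
$$
These seminorms do not change if $f$ is replaced with $f^*$. Clearly, $\Ob_{f,\fE}\le2\|f\|_\fE$, and
\begin{equation}
\label{hom}
\|[f(X),R]\|\le\Ob_{f,\fE}(\delta)\max\big\{\|R\|,\delta^{-1}\|[X,R]\|\big\}
\end{equation}
for every $R$. Let $\xi_0$ be a unit vector. Taking $R=(\cdot,\xi_0)\xi$ and applying $[f(X),R]$ to $\xi_0$, we obtain
\begin{equation}
\label{osc}
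\big\|f(X)-(f(X)\xi_0,\xi_0)I\big\|\le\Ob_{f,\fE}(\delta)\quad\mbox{if}\quad\delta\ge2\|X\|.
\end{equation}

We also need the following standard consequence of the Fourier inversion formula. If $\tau\in C_c^\infty(\R)$ and $B$ is self-adjoint, then
\begin{equation}
\label{smooth}
\|[\tau(B),R]\|\le C_\tau\|[B,R]\|.
\end{equation}

\medskip

{\bf 2.2. Differences and commutators.}
We call $f$ {\it invariant} if $\fE$ is closed under direct sums and unitary equivalence and $f$ respects both operations; cf.\ \cite{HKM}. Every function $F$ on $\fS_n$ with $\Ob_{F,\fS_n}(0+)=0$ is invariant, because it preserves intertwining relations. For invariant $f$, put
$$
\Omega_{f,\fE}(\delta)\df\sup\big\{\|f(X)-f(Y)\|:~X,Y\in\fE,~\h_X=\h_Y,~\|X-Y\|\le\delta\big\}.
$$
The next two lemmas show that our definitions agree with those of the introduction. They are versions of known facts, see \cite{AP1}, \cite{AP3}, and \cite{AP4}.

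\begin{lem}
\label{dc}
If $f$ is invariant, then $\Omega_{f,\fE}\le\Ob_{f,\fE}\le4\,\Omega_{f,\fE}$, and $\|f\|_{\OL(\fE)}$ is the least $C$ such that $\|f(X)-f(Y)\|\le C\|X-Y\|$.
\end{lem}

\Pf The tuple $X\oplus Y$ and the operator $R=\left(\begin{smallmatrix}0&I\\0&0\end{smallmatrix}\right)$ show that $\Omega_{f,\fE}\le\Ob_{f,\fE}$.

Suppose now that $\|R\|\le1$ and $\|[X,R]\|\le\delta$. Passing to $X\oplus X$ and $\left(\begin{smallmatrix}0&R\\R^*&0\end{smallmatrix}\right)$, we may assume that $R=R^*$. For $Q=e^{\ri tR}$, $t>0$, we have $\|QXQ^*-X\|\le t\delta$, and so
$$
\|[f(X),Q]\|=\|f(QXQ^*)-f(X)\|\le\Omega_{f,\fE}(t\delta).
$$
Dividing by $t$ and letting $t\to0$, we get the assertion about $\|f\|_{\OL(\fE)}$. For $t=1/2$ we have $\|Q-I\|\le1/2$, and the power series of $\log Q=\ri R/2$ gives $\|[f(X),R]\|\le4\|[f(X),Q]\|$. $\bl$

\begin{lem}
\label{pts}
Let $f$ be a continuous function on a closed set $E\subset\R^n$. Let $\widehat E$ be the set of commuting tuples with joint spectrum in $E$, and define $f$ on $\widehat E$ by the spectral theorem. Then $\Ob_{f,\widehat E}=\Ob_{f,E}$.
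\end{lem}

\Pf We have to show that \eqref{hom} with $\fE=E$ holds for every $X\in\widehat E$. If $X$ has finite spectrum, we choose an orthonormal basis of joint eigenvectors and compress $R$ to the spans of its finite subsets. In the general case, we approximate $X$ by $\varphi(X)$, where $\varphi$ is a Borel map of the spectrum into itself that takes finitely many values and is uniformly close to the identity. $\bl$

\medskip

{\bf 2.3. Reduction to finite sets.}

\begin{lem}
\label{comp}
Let $\fE\subset\fX\subset\fS_n$, let $f$ be a function on $\fE$, let $\psi:(0,\infty)\to[0,\infty)$, and let $\e\ge0$. Suppose that for every finite set $\fE_0\subset\fE$ and every $\e'>\e$, there is a function $F$ on $\fX$ such that $\Ob_{F,\fX}\le\psi$ and $\|f-F\|_{\fE_0}\le\e'$. Then there is a function $F$ on $\fX$ such that $\Ob_{F,\fX}\le\psi$ and $\|f-F\|_\fE\le\e$.
\end{lem}

\Pf Fix $Y\in\fE$. We consider only sets $\fE_0$ that contain $Y$, and only $\e'\le\e+1$. Inequality \eqref{osc} for $Y\oplus Z$ gives
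$$
\|F(Z)\|\le\|f(Y)\|+\e+1+\psi\big(1+2\|Y\|+2\|Z\|\big),\quad Z\in\fX.
$$
Thus our functions lie in a product of balls, each of which is compact in the weak operator topology. The conditions on $F$ define closed subsets of this product, and these subsets have the finite intersection property. $\bl$

\medskip

{\bf 2.4. Factorization.}
By a {\it graded space} we mean a Hilbert space $\G$ with mutually orthogonal projections $P_0,\dots,P_n$ whose sum is $I$. Direct sums of graded spaces are graded in the obvious way. For a tuple $X$, we consider the self-adjoint operator
$$
D_X\df\sum_{j=1}^nX_j\otimes P_j\quad\mbox{on}\quad\h_X\otimes\G.
$$
Clearly, $\|[D_X,R\otimes I]\|\le\|[X,R]\|$.

The next lemma is a variant of the description of operator Lipschitz functions in terms of Schur multipliers (see \cite{JW}, \cite{KS}, \cite{AP5}). It rests on the Wittstock--Haagerup--Paulsen theorem \cite[Ch.~8]{Pa}: {\it a complete contraction from a subspace of a $C^*$-algebra to the operators on a Hilbert space has the form $a\mapsto U^*\pi(a)V$, where $\pi$ is a $*$-representation of the algebra and $U$, $V$ are contractions}.

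\begin{lem}
\label{fact}
Suppose that $\lambda>0$ and $\Ob_{f,\fE}(\delta)\le\lambda\delta$. Let $X$ be a sum of elements of $\fE$. Then there are a graded space $\G$ and contractions $U,V:\h_X\to\h_X\otimes\G$ such that for every compact operator $R$,
\begin{equation}
\label{UV}
[f(X),R]=\lambda\,U^*\big(\delta R\otimes P_0+[D_X,R\otimes I]\big)V.
\end{equation}
\end{lem}

\Pf Inequality \eqref{hom} for the sums $X\oplus\dots\oplus X$ shows that
$$
\delta R\oplus[X_1,R]\oplus\dots\oplus[X_n,R]\mapsto\lambda^{-1}[f(X),R]
$$
is a complete contraction. It is defined on a subspace of the direct sum of $n+1$ copies of the algebra of compact operators. We apply the theorem quoted above and discard the degenerate part of $\pi$. A nondegenerate representation of this algebra has the form $a_0\oplus\dots\oplus a_n\mapsto\sum_{j=0}^na_j\otimes P_j$, which gives \eqref{UV}. $\bl$

\section{\bf Operator Lipschitz functions}
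\label{lip}

In this section we prove the main result of the paper.

\begin{thm}
\label{main}
Let $E\subset\R^n$ and let $f:E\to\C$ satisfy $\|f\|_{\OL(E)}<\infty$. Then $f$ has an extension $F$ to $\R^n$ such that
$$
\|F\|_{\OL(\R^n)}\le27\,\|f\|_{\OL(E)}.
$$
\end{thm}

We deduce it from an approximation theorem, which takes the place of McShane's formula.

\begin{thm}
\label{appr}
Let $E\subset\R^n$, $f:E\to\C$, and $\delta>0$. If $\Ob_{f,E}(\delta)<\infty$, then there is a function $h$ on $\R^n$ such that
$$
\|f-h\|_E\le7\,\Ob_{f,E}(\delta)\quad\mbox{and}\quad
\|h\|_{\OL(\R^n)}\le27\,\delta^{-1}\Ob_{f,E}(\delta).
$$
\end{thm}

We first construct $h$ under the assumptions that {\it $E$ is finite and $\Ob_{f,E}(\delta)\le\delta/9$}.

Apply Lemma \ref{fact} with $\lambda=1/9$ to the sum of all points of $E$. This tuple acts on the space $\ell^2(E)$ with basis $\{e_x\}$. Let $3a(x)\in\G$ be the $x$th component of $Ve_x$ and let $3b(y)\in\G$ be the $y$th component of $Ue_y$. For $z,x\in\R^n$, put
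$$
\Gamma(z,x)\df\delta P_0+D_z-D_x.
$$
Formula \eqref{UV} with $R=(\cdot,e_x)e_y$ gives
\begin{equation}
\label{ab}
f(y)-f(x)=\big(\Gamma(y,x)a(x),b(y)\big),\qquad\|a(x)\|\le\tfrac13,\quad\|b(y)\|\le\tfrac13,
\end{equation}
for all $x,y\in E$.

Let $\G'=\G\oplus\G\oplus\ell^2(E)$, where the last summand is graded by $P_0=I$. Put
$$
s(x)\df a(x)\oplus b(x)\oplus\tfrac16e_x,\quad x\in E.
$$
Then $\|s(x)\|^2\le\frac29+\frac1{36}=\frac14$. Consider the Catalan numbers
$$
c_1=1,\qquad c_m=\sum_{k=1}^{m-1}c_kc_{m-k},\quad m\ge2.
$$
Their generating function is $\frac12(1-\sqrt{1-4t})$, and so $\sum_mc_m4^{-m}=\frac12$. Hence the vectors
$$
S(x)\df\bigoplus_{m\ge1}c_m^{1/2}s(x)^{\otimes m}
$$
belong to the Fock space $\mathscr F=\bigoplus_{m\ge1}(\G')^{\otimes m}$ and satisfy $\|S(x)\|^2\le\frac12$. We grade $\mathscr F$ by letting the $P_j$ act on the first tensor factor.

For $\mu=\{\mu_x\}\in\C^E$ and a scalar or vector function $\varphi$ on $E$, we write $\mu(\varphi)=\sum_x\mu_x\varphi(x)$. For $z\in\R^n$, we define the linear map $\partial_z:\C^E\to\mathscr F$ and its first component $\partial_z^1$ by
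$$
\partial_z\mu\df\sum_{x\in E}\mu_x\Gamma(z,x)S(x),\qquad
\partial^1_z\mu\df\sum_{x\in E}\mu_x\Gamma(z,x)s(x).
$$
The map $\partial_z$ is injective, since the $\ell^2(E)$ component of $\partial_z^1\mu$ is $\delta\mu/6$. It depends on $z$ as follows:
\begin{equation}
\label{move}
\partial_z\mu=\partial_w\mu+(D_z-D_w)\mu(S).
\end{equation}

Let $\mu^z$ be the vector that minimizes $\|\partial_z\mu\|$ under the constraint $\mu(1)=1$. We put
$$
\rho_z\df\|\partial_z\mu^z\|>0\quad\mbox{and}\quad h(z)\df\mu^z(f).
$$

The idea of choosing interpolation weights by minimizing their spread around $z$ goes back to Backus and Gilbert \cite{BG}; see also \cite{Sh}. Our weights need not be positive, and we have no bound on $\sum_x|\mu^z_x|$. The next lemma replaces such a bound. It uses the classical device that makes a weighted $\ell^2$ space with a subconvolutive weight into an algebra.

\begin{lem}
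\label{hardy}
For all $z\in\R^n$ and $\mu\in\C^E$,
$$
\|\partial_z^1\mu\|^2+\rho_z^2\|\mu(S)\|^2\le\|\partial_z\mu\|^2.
$$
\end{lem}

\Pf Put
$$
q_m=\Big\|\sum_x\mu_x\big(\Gamma(z,x)s(x)\big)\otimes s(x)^{\otimes(m-1)}\Big\|^2.
$$
Then $\|\partial_z\mu\|^2=\sum_{m\ge1}c_mq_m$ and $q_1=\|\partial_z^1\mu\|^2$.

By the definition of $\rho_z$, we have $\rho_z^2|\nu(1)|^2\le\|\partial_z\nu\|^2$ for every $\nu\in\C^E$. We apply this to $\nu_x=\mu_x\,(S(x),e)$ and sum over the vectors $e$ of an orthonormal basis of $\mathscr F$. This gives
\begin{align*}
\rho_z^2\|\mu(S)\|^2&\le\Big\|\sum_x\mu_x\big(\Gamma(z,x)S(x)\big)\otimes S(x)\Big\|^2\\
&=\sum_{k,l\ge1}c_kc_l\,q_{k+l}=\sum_{m\ge2}c_mq_m.\quad\bl
\end{align*}

\begin{lem}
\label{gl}
If $\mu(1)=0$, then $|\mu(f)|\le\|\partial_z\mu\|$ for every $z\in\R^n$.
\end{lem}

\Pf Let $\nu=\mu^z$. We have
$$
\Gamma(y,x)=\Gamma(z,x)-(I-P_0)\Gamma(z,y),
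$$
and the last term is self-adjoint. Multiply \eqref{ab} by $\mu_x\bar\nu_y$ and sum over $x$ and $y$. Since $\mu(1)=0$ and $\nu(1)=1$, we get
$$
-\mu(f)=\Big(\sum_x\mu_x\Gamma(z,x)a(x),\,\nu(b)\Big)
-\Big(\mu(a),\,(I-P_0)\sum_y\nu_y\Gamma(z,y)b(y)\Big).
$$
Therefore
\begin{align*}
|\mu(f)|&\le\|\partial_z^1\mu\|\cdot\|\nu(S)\|+\|\mu(S)\|\cdot\|\partial_z^1\nu\|\\
&\le\big(\|\partial_z^1\mu\|^2+\rho_z^2\|\mu(S)\|^2\big)^{1/2}
\big(\|\nu(S)\|^2+\rho_z^{-2}\|\partial_z^1\nu\|^2\big)^{1/2}.
\end{align*}
By Lemma \ref{hardy}, the first factor is at most $\|\partial_z\mu\|$ and the second is at most $1$. $\bl$

\begin{lem}
\label{key}
We have $\|f-h\|_E\le\delta/\sqrt2$ and $\|h\|_{\OL(\R^n)}\le3$.
\end{lem}

\Pf Let $\mathscr M_0=\{\mu:\mu(1)=0\}$. By minimality, the unit vector $\theta_z\df\rho_z^{-1}\partial_z\mu^z$ is orthogonal to $\partial_z\mathscr M_0$. By Lemma \ref{gl}, there is $\nu^z\in\mathscr M_0$ such that the vector $g_z\df\partial_z\nu^z$ has norm at most $1$ and $\mu(f)=(\partial_z\mu,g_z)$ for $\mu\in\mathscr M_0$. Since $\mu-\mu(1)\mu^z\in\mathscr M_0$, it follows that for every $\mu\in\C^E$,
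\begin{equation}
\label{norm}
(\partial_z\mu,\theta_z)=\rho_z\,\mu(1)\quad\mbox{and}\quad
(\partial_z\mu,g_z)=\mu(f)-h(z)\mu(1).
\end{equation}
For $z=x\in E$ and $\mu=e_x$, the second equality gives
$$
|f(x)-h(x)|\le\|\delta P_0S(x)\|\le\delta/\sqrt2.
$$

Put $p_z\df\mu^z(S)$ and $r_z\df\rho_z\nu^z(S)$. By Lemma \ref{hardy}, $\|p_z\|\le1$ and $\|r_z\|\le1$. Let $z,w\in\R^n$ and $\Delta=D_z-D_w$. We use \eqref{move} and \eqref{norm} three times:
\begin{align}
h(w)-h(z)&=(\partial_z\mu^w,g_z)=\rho_w(\theta_w,g_z)+(\Delta p_w,g_z),\label{i1}\\
\rho_z(\theta_w,\theta_z)&=(\theta_w,\partial_z\mu^z)=\rho_w+(\Delta\theta_w,p_z),\label{i2}\\
\rho_z(\theta_w,g_z)&=\rho_z(\theta_w,\partial_z\nu^z)=(\Delta\theta_w,r_z).\label{i3}
\end{align}
We express $\rho_w$ from \eqref{i2}, substitute it in \eqref{i1}, and then remove $\rho_z$ by means of \eqref{i3}. The result is
\begin{equation}
\label{three}
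h(w)-h(z)=(\Delta p_w,g_z)+(\Delta\theta_w,r_z)(\theta_w,\theta_z)-(\Delta\theta_w,p_z)(\theta_w,g_z).
\end{equation}

Each of the three terms in \eqref{three} has the form $\big((D_z-D_w)\alpha(w),\beta(z)\big)$. Here $\alpha$ and $\beta$ take values in the unit ball of $\mathscr F$ or of $\mathscr F\otimes\mathscr F$, the latter space being graded by its first factor. Let $X$ be the sum of points $z^1,\dots,z^N$ and let $R=\{R_{kl}\}$ be an $N\times N$ matrix. Then
$$
\Big\{R_{kl}\big((D_{z^k}-D_{z^l})\alpha(z^l),\beta(z^k)\big)\Big\}_{k,l}=B^*[D_X,R\otimes I]A,
$$
where the contractions $A$ and $B$ are given by $Ae_l=e_l\otimes\alpha(z^l)$ and $Be_k=e_k\otimes\beta(z^k)$. This matrix has norm at most $\|[X,R]\|$. Hence $\|[h(X),R]\|\le3\|[X,R]\|$. $\bl$

\medskip

{\bf Proof of Theorem \ref{appr}.} If $\Ob_{f,E}(\delta)=0$, then $f$ is constant. Otherwise, we multiply $f$ by a number so that $\Ob_{f,E}(\delta)=\delta/9$. Lemma \ref{key} applies to every finite subset of $E$. Lemma \ref{comp} with $\psi(t)=3t$ and $\e=\delta/\sqrt2$ now gives the result, because $9/\sqrt2<7$. $\bl$

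\medskip

{\bf Proof of Theorem \ref{main}.} For every $\delta>0$, Theorem \ref{appr} gives a function $h$ with $\|h\|_{\OL(\R^n)}\le27\|f\|_{\OL(E)}$ and $\|f-h\|_E\le7\delta\|f\|_{\OL(E)}$. It remains to apply Lemma \ref{comp} with $\e=0$. $\bl$

\medskip

{\bf Remark.} The case $n=2$ covers functions of normal operators, and hence functions of unitary operators defined on closed subsets of the circle.

\section{\bf General moduli of continuity}
\label{mod}

In this section we extend functions that need not be operator Lipschitz. For $\fE\subset\fX\subset\fS_n$ and a function $f$ on $\fE$, we consider the $K$-functional
$$
K_{f,\fE,\fX}(\delta)\df\inf_h\big(\|f-h\|_\fE+\delta\|h\|_{\OL(\fX)}\big),
$$
where $h$ ranges over the functions on $\fX$.

\begin{thm}
\label{Kf}
Let $E\subset\R^n$ and let $f$ be a function on $E$ with finite $\Ob_{f,E}$. Then
\begin{equation}
\label{Keq}
\tfrac12\,\Ob_{f,E}\le K_{f,E,\R^n}\le34\,\Ob_{f,E}.
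\end{equation}
Moreover, $f$ has an extension $F$ to $\R^n$ such that
$$
\Ob_{F,\R^n}(\delta)\le\const\Ob_{f,E}(\delta)\quad\mbox{for all}\quad\delta>0.
$$
\end{thm}

If $E$ is closed and $\Ob_{f,E}(0+)=0$, then $F$ is continuous, and by Lemmas \ref{dc} and \ref{pts} the theorem can be restated in terms of operator differences. An earlier link between operator moduli of continuity and operator Lipschitz seminorms, those of the restrictions of $f$ to $\delta$-nets, was found in \cite{AP3} and \cite{AP4}.

To get one extension that serves all $\delta$, we need the following lemma. It adapts the argument behind the $K$-divisibility theorem of Brudnyi and Krugljak \cite{BK}.

\begin{lem}
\label{div}
Let $\fE$ be a finite subset of $\fX$, and suppose that $K=K_{f,\fE,\fX}$ satisfies $K(0+)=0$. Then $f$ has an extension $F$ to $\fX$ such that $\Ob_{F,\fX}\le\const K$.
\end{lem}

\Pf Passing to real and imaginary parts, we may assume that all functions take self-adjoint values. For $t\ge0$, put
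$$
e(t)\df\min\big\{\|f-h\|_\fE:~\|h\|_{\OL(\fX)}\le t\big\}.
$$
The minimum is attained by Lemma \ref{comp}. The function $e$ is nonincreasing, and $e(\infty)=0$ because $K(0+)=0$. Inequality \eqref{osc}, applied to $h$ and to the sum of all elements of $\fE$, shows that $e(0+)=e(0)$.

Put $t_0=0$ and $\e_0=e(0)$. If $\e_{i-1}>0$, let $t_i$ be the least number of the form $2^k$, $k\in\mathbb Z$, such that $e(t_i)\le\e_{i-1}/2$, and put $\e_i=e(t_i)$. The process stops if $\e_i=0$. We have
$$
\e_i\le\e_{i-1}/2,\qquad t_i\ge2t_{i-1},\qquad e(t_i/2)>\e_{i-1}/2.
$$
By the last inequality, every $h$ satisfies either $\|h\|_{\OL(\fX)}>t_i/2$ or $\|f-h\|_\fE>\e_{i-1}/2$. Hence
\begin{equation}
\label{min}
\min\{\e_{i-1},\delta t_i\}\le2K(\delta).
\end{equation}

Let $h_i$ be a minimizer for $e(t_i)$. Fix a real function $\tau\in C_c^\infty(\R)$ such that $\tau(t)=t$ on $[-1,1]$, and put
$$
d_i\df2\e_{i-1}\,\tau\left(\frac{h_i-h_{i-1}}{2\e_{i-1}}\right),\qquad F\df h_0+\sum_{i\ge1}d_i.
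$$
We have $\|d_i\|_\fX\le\const\e_{i-1}$, and so the series converges uniformly. On $\fE$ we have $d_i=h_i-h_{i-1}$, and so $F$ extends $f$. By \eqref{smooth}, $\|d_i\|_{\OL(\fX)}\le\const t_i$. Thus
$$
\Ob_{F,\fX}(\delta)\le\const\sum_{i\ge1}\min\{\e_{i-1},\delta t_i\}.
$$
The $t_i$ increase geometrically and the $\e_i$ decrease geometrically, so the sum is at most four times its largest term. The result follows from \eqref{min}. $\bl$

\medskip

{\bf Proof of Theorem \ref{Kf}.} The left inequality in \eqref{Keq} follows from
$\Ob_{f,E}(\delta)\le2\|f-h\|_E+\delta\|h\|_{\OL(\R^n)}$, and the right one follows from Theorem \ref{appr}. On a finite set $E_0\subset E$, the function $f$ coincides with a polynomial, and so $\Ob_{f,E_0}(0+)=0$. By \eqref{Keq} and Lemma \ref{div}, $f|E_0$ has an extension $F$ with $\Ob_{F,\R^n}\le\const\Ob_{f,E}$. It remains to apply Lemma \ref{comp}. $\bl$

\section{\bf Functions of noncommuting operators}
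\label{nc}

In this section $\fE$ is an arbitrary set of tuples. We show that an extension to all tuples exists if we allow the loss that occurs in \eqref{ost}. Let $\omega$ be a modulus of continuity, that is, a continuous nondecreasing subadditive function on $[0,\infty)$ that vanishes only at $0$. We assume that $\omega_*$ is finite. Since $\omega_*(\delta)=\int_1^\infty\omega(\delta t)t^{-2}\,dt$, we have $\omega\le\omega_*$ and $\omega_*(0+)=0$.

\begin{thm}
\label{ncext}
Let $f$ be a function on a set $\fE\subset\fS_n$ such that $\Ob_{f,\fE}\le\omega$. Then $f$ has an extension $F$ to $\fS_n$ such that $\Ob_{F,\fS_n}\le\const\omega_*$.
\end{thm}

Together with Lemma \ref{dc}, this gives the following result.

\begin{cor}
\label{hol}
Let $0<\alpha<1$ and let $f$ be an invariant function such that $\|f(X)-f(Y)\|\le\|X-Y\|^\alpha$ on $\fE$. Then $f$ has an invariant extension $F$ to $\fS_n$ such that
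$$
\|F(X)-F(Y)\|\le\const(1-\alpha)^{-1}\|X-Y\|^\alpha.
$$
\end{cor}

The proof of Theorem \ref{ncext} requires two lemmas. In both of them, $X$ is a fixed tuple on $\h$ and $T$ is a self-adjoint operator on $\h$.

Let $\G$ be a graded space and let $W:\h\to\h\otimes\G$ be an operator. For $\eta\in\h$, we denote by $\eta^*$ the operator $\xi\otimes g\mapsto(\xi,\eta)g$ from $\h\otimes\G$ to $\G$. Let $\cL(W)$ be the closed subspace of $\C\oplus\C\oplus\G\oplus\G$ spanned by the vectors
\begin{equation}
\label{gen}
\big((\xi,\eta),\,(T\xi,\eta),\,\eta^*W\xi,\,\eta^*D_XW\xi\big),\quad\xi,\eta\in\h.
\end{equation}
Let $T'$ be an operator on $\h$ and let $W',\dot W:\h\to\h\otimes\G$. We say that the triple $(T',W',\dot W)$ is {\it admissible for} $W$ if
$$
\big(\xi,\,T'\xi,\,W'\xi,\,D_XW'\xi+\dot W\xi\big)\in\h\otimes\cL(W)\quad\mbox{for all}\quad\xi\in\h.
$$
The triple $(T,W,0)$ is admissible. If $W=W^1\oplus W^2$ maps $\h$ to $\h\otimes(\G^1\oplus\G^2)$, then the coordinate projections map $\cL(W)$ into $\cL(W^i)$. Hence the components of a triple admissible for $W$ are admissible for $W^1$ and $W^2$.

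\begin{lem}
\label{pair}
Suppose that \eqref{UV} holds with $f(X)=T$. If $(T',V',\dot V)$ is admissible for $V$ and $(T'',U',\dot U)$ is admissible for $U$, then
$$
(T'')^*-T'=\lambda\big((\dot U+\delta P_0U')^*V'-(U')^*\dot V\big).
$$
\end{lem}

\Pf Consider the bounded sesquilinear form on $\C\oplus\C\oplus\G\oplus\G$ whose value at $(a,b,c,d)$ and $(a',b',c',d')$ is
$$
a\overline{b'}-b\overline{a'}-\lambda\big((c,d')-(d,c')+\delta(P_0c,c')\big).
$$
Take $R=(\cdot,\eta)\eta'$ in \eqref{UV}, apply both sides to $\xi$, and take the inner product with $\xi'$. The resulting equality says that the form vanishes on the vectors \eqref{gen} built from $(V,\xi,\eta)$ and from $(U,\xi',\eta')$. Thus it vanishes on $\cL(V)\times\cL(U)$. Expanding in an orthonormal basis of $\h$, we see that its tensor product with the inner product of $\h$ vanishes on $(\h\otimes\cL(V))\times(\h\otimes\cL(U))$. For our two triples this means that
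$$
(T'')^*-T'=\lambda\big((D_XU'+\dot U)^*V'-(U')^*(D_XV'+\dot V)+\delta(U')^*P_0V'\big).
$$
The terms with $D_X$ cancel, because $D_X$ is self-adjoint. $\bl$

\medskip

Let $\mathscr N$ be a Hilbert space. Suppose that $\Phi$ assigns to every tuple $Z$ an operator $\Phi(Z):\h_Z\to\h_Z\otimes\mathscr N$ and that $\Phi$ respects direct sums. We call $\Phi$ {\it $\delta$-regular} if
$$
\|\Phi(Z)\|\le\const\quad\mbox{and}\quad
\|\Phi(Z)R-(R\otimes I)\Phi(Z)\|\le\const\delta^{-1}\|[Z,R]\|.
$$
If $\Phi$ and $\Psi$ are $\delta$-regular, then the Leibniz rule and the equality $\|[Z,R^*]\|=\|[Z,R]\|$ give
\begin{equation}
\label{prod}
\|\Psi^*\Phi\|_{\OL(\fS_n)}\le\const\delta^{-1}.
\end{equation}

\begin{lem}
\label{reg}
Let $\|T\|\le1$, $\|W\|^2\le3$, and $\delta>0$. Then there are $\delta$-regular functions $t$, $\Phi$, and $\Psi$ such that the triple $\big(t(X),\Phi(X),\delta\Psi(X)\big)$ is admissible for $W$.
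\end{lem}

\Pf For a tuple $Z$, let $\Pi(Z)$ be the orthogonal projection onto the closed subspace
$$
\cL_Z\df\big\{\big(a,b,c,\delta^{-1}(d-D_Zc)\big):~(a,b,c,d)\in\h_Z\otimes\cL(W)\big\}.
$$
Clearly, $\Pi$ respects direct sums. We write $R$ for $R\otimes I$. The space $\h_Z\otimes\cL(W)$ is invariant under $R$. Hence, if $\zeta\in\cL_Z$ has third component $c$, then $R\zeta$ differs from an element of $\cL_Z$ by $\big(0,0,0,\delta^{-1}[D_Z,R]c\big)$. Therefore
$$
\|(I-\Pi(Z))R\,\Pi(Z)\|\le\delta^{-1}\|[Z,R]\|.
$$
The same holds for $R^*$, and so $\|[\Pi(Z),R]\|\le\delta^{-1}\|[Z,R]\|$.

Put $J\xi=(\xi,0,0,0)$ and $\chi(Z)=J^*\Pi(Z)J$. For $\xi\in\h$, the vector $\zeta=(\xi,T\xi,W\xi,0)$ belongs to $\cL_X$. Hence
$$
\|\xi\|^2=(\zeta,\Pi(X)J\xi)\le\sqrt5\,\|\xi\|\cdot\|\Pi(X)J\xi\|,
$$
and so $\frac15I\le\chi(X)\le I$. Fix $\tau\in C_c^\infty(\R)$ such that $\tau(s)=1/s$ on $[\frac15,1]$, and put
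$$
\Xi(Z)\df\Pi(Z)J\,\tau(\chi(Z)).
$$
By \eqref{smooth}, $\Xi$ is $\delta$-regular. The range of $\Xi(X)$ lies in $\cL_X$, and its first component is $J^*\Xi(X)=I$. The other three components of $\Xi$ are the required functions. $\bl$

\medskip

{\bf Proof of Theorem \ref{ncext}.} We may assume that the values of $f$ are self-adjoint. By Lemmas \ref{comp} and \ref{div}, it suffices to prove that
\begin{equation}
\label{Knc}
K_{f,\fE,\fS_n}(\delta)\le\const\omega_*(\delta)
\end{equation}
for finite $\fE$. Let $X$ be the sum of all elements of $\fE$ and let $T=f(X)$. Put $\delta_k=2^{m-k}\delta$, where $m\ge1$ is so large that $\delta_0\ge2\|X\|$. Multiplying $f$ and $\omega$ by the same number, we may assume that $\omega(\delta_0)=1$. By \eqref{osc}, we may subtract a real constant from $f$ so that $\|T\|\le1$.

For $0\le k\le m+1$, let $U_k$ and $V_k$ be given by Lemma \ref{fact} with $\delta_k$ in place of $\delta$ and $\lambda=\omega(\delta_k)/\delta_k$. For $0\le k\le m$, we apply Lemma \ref{reg} to $W=U_k\oplus V_k\oplus V_{k+1}$ and $\delta_k$. We obtain $\delta_k$-regular functions
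$$
t_k,\qquad\Phi_k=u_k\oplus v_k\oplus w_k,\qquad\Psi_k=\dot u_k\oplus\dot v_k\oplus\dot w_k.
$$

Let $1\le k\le m$ and evaluate all these functions at $X$. The triple $(t_k,u_k,\delta_k\dot u_k)$ is admissible for $U_k$. The three triples
$$
(t_k,\,v_k,\,\delta_k\dot v_k),\qquad(t_{k-1},\,w_{k-1},\,2\delta_k\dot w_{k-1}),\qquad(T,\,V_k,\,0)
$$
are admissible for $V_k$. Thus Lemma \ref{pair} gives three identities. Subtracting the first from the second, we get $t_k(X)-t_{k-1}(X)=d_k(X)$, where
$$
d_k\df\omega(\delta_k)\Big((\dot u_k+P_0u_k)^*(w_{k-1}-v_k)-u_k^*(2\dot w_{k-1}-\dot v_k)\Big).
$$
The function $d_k$ is defined on all tuples. By \eqref{prod},
$$
\|d_k\|_{\OL(\fS_n)}\le\const\omega(\delta_k)/\delta_k.
$$
Subtracting the first identity from the third for $k=m$, we get, at the point $X$,
$$
t_m-T=\omega(\delta)\Big((\dot u_m+P_0u_m)^*(V_m-v_m)+u_m^*\dot v_m\Big).
$$

Put $h=t_0+d_1+\dots+d_m$. This function respects direct sums and $h(X)=t_m(X)$. Hence $\|f-h\|_\fE\le\const\omega(\delta)$. Finally,
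$$
\|h\|_{\OL(\fS_n)}\le\const\sum_{k=0}^m\frac{\omega(\delta_k)}{\delta_k}
\le\const\int_\delta^\infty\frac{\omega(t)}{t^2}\,dt,
$$
which proves \eqref{Knc}. $\bl$

\section{\bf Dissipative operators}
\label{dis}

In this section we identify an operator $L$ with the pair $(\operatorname{Re}L,\operatorname{Im}L)\in\fS_2$. Normal operators correspond to commuting pairs, and $L$ is dissipative if $\operatorname{Im}L\ge0$.

Let $0<\a<1$, and let $f$ be a bounded analytic function in the upper half-plane whose boundary values belong to the H\"older class $\Lambda_\alpha(\R)$. By \cite[Theorem 7.1]{AP2},
$$
\|f(L)-f(M)\|\le\const(1-\alpha)^{-1}\|f\|_{\Lambda_\alpha}\|L-M\|^\alpha
$$
for dissipative $L$ and $M$. Corollary \ref{hol} allows us to admit perturbations that destroy dissipativity.

\begin{cor}
For such $f$, there is an invariant function $F$ on all operators such that $F(L)=f(L)$ for dissipative $L$ and
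$$
\|F(L)-F(M)\|\le\const(1-\alpha)^{-2}\|f\|_{\Lambda_\alpha}\|L-M\|^\alpha
$$
for arbitrary $L$ and $M$.
\end{cor}

In the same way, the H\"older estimates of \cite{APPS} and \cite{NP} give H\"older extensions of the spectral calculus from commuting tuples to all tuples.

We now show that this fails in the Lipschitz case. Put
$$
f_0(\zeta)\df\zeta^2/\bar\zeta,\quad\zeta\in\C\setminus\{0\},\qquad f_0(0)\df0.
$$
This is a known example of an operator Lipschitz function on $\C$ that is not differentiable at the origin, see \cite{AP4} and \cite{AP5}. Indeed, let $\varkappa(\zeta)=\zeta/\bar\zeta$ and $\varkappa(0)=1$. Then
$$
f_0(\zeta)-f_0(\eta)=\big(\varkappa(\zeta)+\varkappa(\eta)\big)(\zeta-\eta)-\varkappa(\zeta)\varkappa(\eta)(\bar\zeta-\bar\eta),
$$
and so $\|f_0\|_{\OL(\R^2)}\le6$.

\begin{thm}
\label{no}
Let $\fX$ be the set of pairs $Z$ of self-adjoint matrices of size $1$ or $3$ with $\|Z\|\le1$. No function $F$ with $\|F\|_{\OL(\fX)}<\infty$ coincides with $f_0$ on $\fX\cap\R^2$.
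\end{thm}

\Pf As in the classical counterexamples for $|x|$, we use the triangular truncation of the Hilbert matrix. Suppose that $F$ exists, and let $C=\max\{1,\|F\|_{\OL(\fX)}\}$. Placing $R$ in a corner of a block matrix, we see that
\begin{equation}
\label{quasi}
\|F(A)R-RF(B)\|\le C\max_j\|A_jR-RB_j\|
\end{equation}
for all sums $A$ and $B$ of elements of $\fX$.

Define a pair $Z$ on $\C^3$ by $Z_j=(\cdot,e_3)e_j+(\cdot,e_j)e_3$, $j=1,2$. Put $F_k=2^kF(2^{-k}Z)$. Inequality \eqref{quasi} with $A=2^{-k}Z$ and $B=0\in\R^2$ shows that $\|F_k\|\le C$.

Let $x=(x_1,x_2)$ be one of the three cube roots of unity, and put $\hat x=x_1e_1+x_2e_2$. Then
$$
Z_j\hat x=x_je_3,\qquad Z_je_3=e_j,\qquad f_0(2^{-l}x)=2^{-l}.
$$
Let $A=\bigoplus_{k=1}^N2^{-k}Z$ and $B=\bigoplus_{l=1}^N2^{-l}x$. We define the matrix $R$ with entries in $\C^3$ by $R_{kk}=0$ and
$$
R_{kl}=\frac{2^k}{k-l}\,\hat x\quad\mbox{for}\quad k<l,\qquad
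R_{kl}=-\frac{2^l}{k-l}\,e_3\quad\mbox{for}\quad k>l.
$$
For $k\ne l$, the entry $(2^{-k}Z_j-2^{-l}x_j)R_{kl}$ of $A_jR-RB_j$ differs from $(k-l)^{-1}x_je_3$ by a vector of norm at most $2^{-|k-l|}$. By Hilbert's inequality and the Schur test, $\|A_jR-RB_j\|\le\pi+2$.

The entry $(2^{-k}F_k-2^{-l})R_{kl}$ of $F(A)R-RF(B)$ differs by a vector of norm at most $C2^{-|k-l|}$ from
$$
\frac{F_k\hat x}{k-l}\quad\mbox{if}\quad k<l,\qquad\frac{e_3}{k-l}\quad\mbox{if}\quad k>l.
$$
By \eqref{quasi}, the matrix with these entries and with zero diagonal has norm at most $C(\pi+4)$. We average it over the three values of $x$. The vectors $\hat x$ add up to zero, so the entries with $k<l$ disappear. Thus the triangular matrix $\{(k-l)^{-1}\}_{1\le l<k\le N}$ has norm at most $C(\pi+4)$ for every $N$. This is impossible, since the sum of its entries grows like $N\log N$. $\bl$

\medskip

For $Z\in\fX$, the matrix $Z_1+\ri Z_2+\ri I$ is dissipative. Hence Theorem \ref{no} and Lemma \ref{dc} give the following result.

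\begin{cor}
The function $f(\zeta)=f_0(\zeta-\ri)$ is operator Lipschitz on $\C$. However, no invariant function $F$ on the set of dissipative matrices satisfies both $F(N)=f(N)$ for normal $N$ and $\|F(L)-F(M)\|\le C\|L-M\|$ with $C$ independent of the size.
\end{cor}

{\bf Remark.} Theorem \ref{no} shows that $\omega_*$ cannot be replaced with $\omega$ in Theorem \ref{ncext} for all moduli of continuity. We do not know whether $\omega_*$ is the optimal function there. We also do not know the best constant in Theorem \ref{main}, or whether for fixed $n$ the extension can be chosen to depend linearly on $f$.

\end{document}
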